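\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\QA}{\mathsf{QA}}
\newcommand{\PB}{\mathsf{PB}}
\newcommand{\Heis}{\mathsf{H}}
\newcommand{\Eu}{\mathsf{Eu}}
\newcommand{\hs}{\hat\sigma}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\rk}{rk}

\begin{document}

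\title{Deformations of elliptic quantum projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the elliptic algebras $Q_{n,k}$ of Feigin and Odesskii cannot be deformed any further: whenever they are noncommutative, they sweep out an irreducible component of the space of quadratic algebras deforming the polynomial ring. The proof passes to the semiclassical limit, a Poisson structure on $\PP^{n-1}$, and shows that its second Poisson cohomology is two-dimensional for every elliptic curve. The Poisson structure need not be generically symplectic. Using deformation quantization, we then show that the centre of a very general $Q_{n,k}$ is a polynomial ring on $d=\gcd(n,k+1)$ generators of degree $n/d$.
\end{abstract}

\tableofcontents

\section{Introduction}

A quantum deformation of $\PP^{n-1}$ can be presented by a quadratic algebra with $n$ generators and the Hilbert series of a polynomial ring. Such algebras are points of a projective scheme $\QA_n$, and the basic classification problem is to find the irreducible components of $\QA_n$ through the commutative point. For $n=3$, the answer comes from the work of Artin--Schelter~\cite{AS} and Artin--Tate--Van den Bergh~\cite{ATV}. For $n=4$, Pym~\cite{Pym15} showed that the Calabi--Yau deformations form six families. In both cases, one of the components consists of Sklyanin algebras, which are built from elliptic curves.

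Feigin and Odesskii~\cite{FO89,Od} extended these algebras to all dimensions. Their algebras $Q_{n,k}(\tau,\eta)$ depend on coprime integers $0<k<n$, an elliptic curve $C=\CC/(\ZZ+\tau\ZZ)$ and a point $\eta\in C$. They are commutative when $k=n-1$, so we assume throughout that
\[
1\le k\le n-2,\qquad \gcd(n,k)=1,\qquad\text{and we put}\quad d=\gcd(n,k+1).
\]
These algebras are commonly regarded as generic quantum projective spaces. The problem addressed here is whether they really are generic: does $Q_{n,k}$ fill out a component of $\QA_n$, or is it a special member of some larger family?

What is known depends on $d$. The semiclassical limit of $Q_{n,k}$ is a Poisson structure on $\PP^{n-1}$ whose general symplectic leaf has codimension $d-1$. When $d=1$, one can use log symplectic geometry. In this way Pym~\cite{Pym17} treated the Poisson structure for $(n,k)=(5,1)$, and Pym and Schedler~\cite{PS} solved the problem for $k=1$ and $n$ odd. The other cases with $d=1$ are reached by smoothing toric structures, in work of Matviichuk, Pym and Schedler~\cite{Ma,MPS1,MPS2}. When $d>1$ there is no open leaf. To our knowledge only the case $(4,1)$ was known, through the classification of foliations on $\PP^3$, and the problem was open even for the Sklyanin algebras $Q_{n,1}$ with $n\ge6$ even. We solve it for all $n$ and $k$:

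\begin{theorem}\label{thm:quantum}
The closure of the union of the $\mathrm{GL}_n$-orbits of the algebras $Q_{n,k}(\tau,\eta)$ is a generically reduced irreducible component of $\QA_n$, of dimension $n^2+1$. More precisely, for every $\tau$ and all sufficiently small $\eta\ne0$, the scheme $\QA_n$ is smooth at $Q_{n,k}(\tau,\eta)$, and every algebra in an analytic neighbourhood of this point is isomorphic to some $Q_{n,k}(\tau',\eta')$.
\end{theorem}

The deformations in the theorem are not assumed to be Calabi--Yau, or to have any symmetry.

Our strategy is the one used in~\cite{Pym15}: Kontsevich's quantization theorem turns a question about components of $\QA_n$ into a question about Poisson structures, which can be studied through their foliations. Thus Theorem~\ref{thm:quantum} will follow from its semiclassical counterpart. Let $\hs_\tau$ be the quadratic Poisson bracket obtained from $Q_{n,k}(\tau,\eta)$ as $\eta\to0$, and let $\sigma$ be the induced Poisson structure on $\PP^{n-1}$.

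\begin{theorem}\label{thm:poisson}
For every $\tau$, the Poisson cohomology of $\sigma$ satisfies $H^1_\sigma(\PP^{n-1})=0$ and $\dim H^2_\sigma(\PP^{n-1})=2$. The scheme of quadratic Poisson structures is smooth of dimension $n^2+1$ at $\hs_\tau$, and every nearby point is linearly equivalent to a multiple of some $\hs_{\tau'}$.
\end{theorem}

The vanishing of $H^1$ is due to Hua and Polishchuk~\cite{HP2}, and we recover it along the way. No classification of the relevant foliations is available to compute $H^2$. We use instead the description of the leaves as the fibres of a map to the stack of vector bundles on $C$~\cite{FO98,Po98}. Poisson cohomology becomes the relative de Rham cohomology of this map, whose fibres are open subsets of projective spaces. The main work is to show that the second cohomology of a general fibre is just $H^1(C)$.

Quantization then gives the description of the centre predicted by Feigin and Odesskii~\cite{FO89,Od}. It is classical for $n\le4$, but we do not know of a proof for general $(n,k)$ in the literature.

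\begin{theorem}\label{thm:centre}
For every $\tau$ and all but countably many $\eta$, the centre of $Q_{n,k}(\tau,\eta)$ is a polynomial ring on $d$ generators of degree $n/d$.
\end{theorem}

\emph{Outline:} In Section~\ref{sec:limit}, we compute the semiclassical limit and express it in terms of vector bundles. Section~\ref{sec:top} determines the topology of the fibres. Theorems~\ref{thm:poisson} and~\ref{thm:quantum} are proved in Section~\ref{sec:def}, and Theorem~\ref{thm:centre} in Section~\ref{sec:centre}.

\section{Passage to the semiclassical limit}\label{sec:limit}

\subsection{Quadratic algebras and quadratic brackets}

Write $\Lambda^2$ and $S^2$ for the skew and symmetric tensors in $\CC^n\otimes\CC^n$. Inside the Grassmannian of $\binom n2$-dimensional spaces of quadratic relations, let $\QA_n$ be the determinantal subscheme on which the cubic part of the algebra has dimension at least $\binom{n+2}3$. Near the commutative point $\Lambda^2$, a space of relations has the form $\{w-p(w):w\in\Lambda^2\}$, and we use $p\in\Hom(\Lambda^2,S^2)$ as a coordinate. The same vector space contains the cone $\PB_n$ of quadratic Poisson brackets, cut out by the Jacobi identity.

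\begin{theorem}[Kontsevich~\cite{K01,K03}; see also {\cite[Section 2.1]{Pym15}}]\label{thm:kont}
Deformation quantization identifies the formal neighbourhood of $0$ in $\PB_n$ with that of the commutative point in $\QA_n$. Moreover:
\begin{enumerate}
\item Taking semiclassical limits identifies the tangent cone of $\QA_n$ at this point with the scheme $\PB_n$.
\item If a formal arc through $0$ in $\PB_n$ quantizes to the graded $\CC[[\hbar]]$-algebra $A$, then every homogeneous Casimir of the arc is congruent modulo $\hbar$ to a central element of $A$ of the same degree.
\end{enumerate}
\end{theorem}

The last statement is the degree-zero part of the tangent map of the formality morphism~\cite[Section 8]{K03}.

\subsection{The elliptic algebras}

Put $e(x)=\exp(2\pi ix)$ and $q^x=e(\tau x)$. For $\alpha\in\ZZ/n$, let
\[
\theta_\alpha(z)=\sum_{m\equiv\alpha}q^{m(m-n)/2n}\,e\!\left(mz+\tfrac m{2n}\right).
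\]
Congruences are modulo $n$ unless we say otherwise. The algebra $Q_{n,k}(\tau,\eta)$ has generators $x_i$ for $i\in\ZZ/n$, and relations
\begin{equation}\label{eq:rels}
\sum_{r\in\ZZ/n}\frac{\theta_{j-i+(k-1)r}(0)}{\theta_{j-i-r}(-\eta)\,\theta_{kr}(\eta)}\,x_{j-r}x_{i+r}=0 .
\end{equation}
If $\eta$ is not a torsion point, it has the Hilbert series of a polynomial ring~\cite{CKS}. The space of relations is preserved by the Heisenberg group $\Heis\subset\mathrm{GL}_n$ generated by $x_i\mapsto x_{i+1}$ and $x_i\mapsto e(i/n)x_i$, which acts irreducibly on $\CC^n$.

Kronecker's identity~\cite[Chapter VIII]{We} says that, up to a nonzero factor depending only on $\tau$ and $n$,
\[
\frac{\theta_{\alpha+\beta}(z+w)}{\theta_\alpha(z)\theta_\beta(w)}
=\Big(\sum_{h,t\ge0}-\sum_{h,t<0}\Big)q^{ht/n}e(tz+hw),\qquad h\equiv\alpha,\ t\equiv\beta,
\]
where the terms with $ht=0$ are summed as geometric series. Let $\psi$ be the $n$-periodic function with $\psi(0)=0$ and $\psi(\alpha)=\frac12-\frac\alpha n$ for $0<\alpha<n$, and set
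\[
\kappa(\alpha,\beta)=\sum_{h\equiv\alpha,\ t\equiv\beta,\ ht>0}\sgn(t)\,q^{ht/n}
+\delta_{\beta,0}\psi(\alpha)+\delta_{\alpha,0}\psi(\beta).
\]
For $i\ne j$, the relation \eqref{eq:rels} then reads $x_ix_j-x_jx_i=-2\pi in\eta\,\{x_i,x_j\}+O(\eta^2)$, where
\begin{equation}\label{eq:bracket}
\{x_i,x_j\}=\sum_{r\in\ZZ/n}\kappa(j-i-r,kr)\,x_{j-r}x_{i+r}.
\end{equation}
This is the bracket $\hs_\tau$. Thus near $\eta=0$ the algebras define a holomorphic map to the fixed locus $\QA_n^\Heis$, of the form
\begin{equation}\label{eq:p}
p(\tau,\eta)=-2\pi in\eta\,\hs_\tau+O(\eta^2).
\end{equation}

\subsection{Extensions of vector bundles}

Fix a stable bundle $V$ on $C$ of rank $k$ and degree $n$, and let $P\cong\PP^{n-1}$ be the space of lines in $\Ext^1(V,\OO)=H^0(V)^*$. A point $\phi\in P$ gives a nonsplit extension
\[
0\to\OO\to E_\phi\to V\to0,
\]
and $H^1(E_\phi)=0$. Conversely, suppose that $E$ is a bundle of rank $k+1$ with $\det E\cong\det V$ and $H^1(E)=0$. Consider the open set
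\[
F_E=\{s\in\PP H^0(E): E/s\OO\text{ is stable}\}.
\]
For $s\in F_E$ we have $E/s\OO\cong V$, so there is a map $F_E\to P$. It is a principal $\Aut(E)/\CC^\times$-bundle over $\{\phi:E_\phi\cong E\}$. If $s$ maps to $\phi$, then
\begin{equation}\label{eq:tangent}
T_sF_E=H^0(E)/\CC s=\phi^\perp=T^*_\phi P .
\end{equation}

\begin{proposition}\label{prop:compare}
For a suitable basis $x_i$ of $H^0(V)$, the derivative $T_\phi^*P\to T_\phi P$ of the map $F_E\to P$ is contraction with $\sigma$.
\end{proposition}

This description goes back to~\cite{FO98,Po98}, and a detailed comparison for $k=1$ is in~\cite{HP1}. Since we need it for all $k$, we include a proof. It is a version of Polishchuk's expression of triple products by the Kronecker function~\cite{Po03}.

\begin{proof}
Write $C=\CC^\times/q^\ZZ$, with coordinate $z$. Let $M$ be the free module over holomorphic functions on $\CC^\times$ with basis $e_0,\dots,e_{k-1}$. Define $e_m$ for all $m\in\ZZ$, and a shift operator $T$, by
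\[
z^te_m=q^{-t(m+kt/2)/n}e_{m+kt},\qquad T(g(z)e_m)=g(qz)e_{m+n}.
\]
The resulting bundle on $C$ is the direct image of a line bundle of degree $n$ on $\CC^\times/q^{k\ZZ}$. It is therefore stable, and after a translation we may take it to be $V$. The sections $y_i=\sum_{m\equiv i}e_m$ form a basis of $H^0(V)$.

An extension is given by $\phi\in M^*$, with shift operator $(g,y)\mapsto(Tg+\phi(Ty),Ty)$. Its pairing with $y\in H^0(V)$ is the constant term $\ct\phi(y)$. We choose the representative for which $\phi_m=\ct\phi(e_m)$ vanishes unless $0\le m<n$, so that $y_i$ takes the value $\phi_i$.

Let a superscript $+$ denote conjugation by $T$. Given $y\in\phi^\perp$, choose a function $g$ and an endomorphism $U$ of $M$ with
\[
g-g^+=\phi(y),\qquad U^+-U=y\otimes\phi .
\]
Conjugation by $1+\epsilon\left(\begin{smallmatrix}g&0\\y&U\end{smallmatrix}\right)$ moves the subbundle $\OO$ in the direction $y$ and changes $\phi$ by $\epsilon(\phi U^+-g\phi)$. We must therefore compute
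\[
\ct\phi(U^+y')-\ct(g\,\phi(y'))
\]
for $y,y'\in\phi^\perp$. By bilinearity we may take $y=y_i$ and $y'=y_j$ with $0\le i,j<n$, provided that we subtract the scalars $\phi_i$ and $\phi_i/k$ from the right-hand sides of the two equations. These corrections cancel on $\phi^\perp$.

For $t,l\in\ZZ$, define $\mu,\nu\in\{0,\dots,n-1\}$ by $\mu\equiv i+kt$ and $\nu\equiv j-kt$, and put $h=\nu-\mu+kt+nl$. We write $[\,\cdot\,]$ for the indicator of a condition. Solving for $g$ divides the coefficient of $z^{-t}$ by $1-q^{-t}$. Expanding the geometric series gives
\[
-\ct(g\,\phi(y_j))=\sum_{t,l}\big([t>0,l>0]-[t<0,l\le0]\big)\,q^{ht/n}\phi_\mu\phi_\nu .
\]
Next, the coefficient of $e_{m-h}$ in $(y_i\otimes\phi)(e_m)$ is $\sum\phi_{m-kt}q^{ht/n}$, summed over those $t$ with $m-h\equiv i+kt$. If $h>0$, the corresponding coefficient of $U^+$ is the sum of these numbers at $m,m+n,m+2n,\dots$. If $h<0$, it is minus their sum at $m-n,m-2n,\dots$. These parts of $U^+$ contribute
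\[
\sum_{t,l}\big([h>0,l\le0]-[h<0,l>0]\big)\,q^{ht/n}\phi_\mu\phi_\nu .
\]
For $h=0$, choose integers with $kk'+nn'=1$. The diagonal part of $U^+$ may be taken to multiply $e_m$ by $\phi_i\,\mathrm{fr}\big(((m-i)n'-1)/k\big)$, where $\mathrm{fr}$ is the fractional part.

In the total, a term with $ht\ne0$ has coefficient $\sgn(t)[ht>0]$. The remaining terms add up to $\phi_i\phi_j$ times
\[
[\delta>0]-[\delta<0,\ k\mid\delta]+\mathrm{fr}\Big(\frac{\delta n'-1}k\Big)
=\psi(\delta)+\psi(k'\delta)+1-\frac1k+\frac\delta n+\frac\delta{nk},
\]
where $\delta=j-i$. This equality follows from $k'\delta/n+n'\delta/k=\delta/nk$ and $|\delta|<n$. An affine function of $j-i$ multiplied by $\phi_i\phi_j$ gives zero on $\phi^\perp\times\phi^\perp$. Hence the derivative is given by the bracket
\[
\{y_i,y_j\}=\sum_{h,t\in\ZZ/n,\ h+kt=j-i}\kappa(h,t)\,y_{i+h}\,y_{i+kt}.
\]
Since $\kappa$ is symmetric, putting $x_i=y_{ki}$ gives \eqref{eq:bracket}.
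\end{proof}

\section{Topology of the spaces of sections}\label{sec:top}

\subsection{Sheaves on the elliptic curve}

The class of a coherent sheaf on $C$ is the pair (rank, degree), and the Euler form is $\chi(w,w')=\rk w\deg w'-\rk w'\deg w$. We write $\mu$ for the slope, which is $+\infty$ for torsion sheaves. We use Serre duality $\Ext^1(G,G')=\Hom(G',G)^*$ and the following standard facts~\cite{At,AB,Po03}.
\begin{itemize}
\item Harder--Narasimhan filtrations split.
\item If $w$ is primitive, a Fourier--Mukai transform identifies families of semistable sheaves of class $mw$ with families of torsion sheaves of length $m$. In particular, the stable sheaves of class $w$ form a universal family over a copy of $C$, parametrized by their determinants.
\item In the smooth stack of sheaves of given class and determinant, those with Harder--Narasimhan factors $G_1,\dots,G_r$ of classes $w_1,\dots,w_r$, in order of decreasing slope, form a smooth substack. Its normal space is $\bigoplus_{i<j}\Ext^1(G_i,G_j)$, of dimension $\sum_{i<j}\chi(w_j,w_i)$. We call $(w_1,\dots,w_r)$ the \emph{type}.
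\end{itemize}

Put $u=(k,n)$ and $v=(k+1,n)$. Since $d\le k+1<n$, we have
\begin{equation}\label{eq:two}
\chi(v/d,u)=n/d\ge2 .
\end{equation}
The classes of nonzero sheaves are the positive elements for the lexicographic order on $\ZZ^2$. There is a unique class $a$ with $0<a<u$ and $\chi(u,a)=1$, and we set $b=u-a$. A type with three or more factors has codimension at least three. So for sheaves of class $u$, the only type of codimension one is $(a,b)$, and the only type of codimension two is
\[
\text{(I)}\quad(2a,\,b-a)\ \text{ if }a<b,\qquad\qquad\text{(II)}\quad(a-b,\,2b)\ \text{ if }a>b .
\]

Let $E$ be semistable of class $v$, with $\det E\cong\det V$. We call $E$ \emph{regular} if the corresponding torsion sheaf is the structure sheaf of a divisor. In this case $E$ has only finitely many subbundles of slope $\mu(E)$. We call $E$ \emph{general} if the divisor is reduced, so that $E$ is a sum of $d$ distinct stable bundles. We call it \emph{subregular} if $E=S_1^{\oplus2}\oplus S_2\oplus\dots\oplus S_{d-1}$ with the $S_i$ stable and distinct.

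Write $X=\PP H^0(E)$ and $V_s=E/s\OO$. Let $\Delta_E\subset X$ be the locus where $V_s$ has type $(a,b)$, and let $\ell:\Delta_E\to C$ record the factor of class $b$. The goal of this section is the following result, in which cohomology has complex coefficients.

\begin{proposition}\label{prop:top}
The following statements hold:
\begin{enumerate}
\item If $E$ is regular or subregular, then $F_E$ is nonempty.
\item If $E$ is regular, then $H^1(F_E)=0$. Moreover, $\Delta_E$ is a smooth irreducible divisor in the open set $F_E\cup\Delta_E$, and it is birational over $C$ to $C\times\PP^{n-3}$. In particular, $\ell^*:H^1(C)\to H^1(\Delta_E)$ is injective.
\item If $E$ is general, then the residue $H^2(F_E)\to H^1(\Delta_E)$ is injective, with image $\ell^*H^1(C)$.
\end{enumerate}
\end{proposition}

We will make repeated use of two lemmas.

\begin{lemma}\label{lem:versal}
Let $s$ be a nonzero section of a vector bundle $K$, with quotient $G$. If $\Hom(G,K)=0$, then the map $t\mapsto K/t\OO$ from $\PP H^0(K)$ to the stack of sheaves with fixed determinant is smooth at $s$.
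\end{lemma}

\begin{proof}
Let $g:K\to G$ be the projection and $\delta\in\Ext^1(G,\OO)$ the extension class. The Serre dual of the derivative $H^0(K)\to\Ext^1(G,G)$ sends $h\in\End G$ to $\delta hg\in\Ext^1(K,\OO)$. If this vanishes, then $hg=g\tilde h$ for some $\tilde h\in\End K$, and so $\tilde hs=\lambda s$ for a scalar $\lambda$. The map $\tilde h-\lambda$ factors through $G$, so it is zero and $h=\lambda$. Hence the derivative maps onto the traceless part of $\Ext^1(G,G)$.
\end{proof}

\begin{lemma}\label{lem:vanish}
Let $s\OO\subsetneq K\subset E$, and suppose that all Harder--Narasimhan slopes of $G=K/s\OO$ exceed $\mu(E)$. Then $\Hom(G,K)=0$ and $H^1(K)=0$.
\end{lemma}

\begin{proof}
The first claim follows from the semistability of $E$. Since $\Hom(G,\OO)=0$, a nonzero map $K\to\OO$ would split the extension, contradicting the first claim.
\end{proof}

\subsection{The boundary divisor}

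\begin{proof}[Proof of parts 1 and 2 of Proposition~\ref{prop:top}]
Let $X'\subset X$ be the open set of sections that are not killed by any nonzero endomorphism of $E$. Lemma~\ref{lem:versal} applies at every point of $X'$, so each type occurs there in its expected codimension. If $E$ is regular, then $X\setminus X'$ lies in the finite union of the subspaces $\PP H^0(E')$, where $E'\subsetneq E$ has slope $\mu(E)$. These have codimension $\deg(E/E')\ge n/d\ge2$. If $E$ is subregular, then $X'$ is nonempty because $h^0(S_1)\ge2$. Part 1 follows.

Now let $E$ be regular. On $C\times F_E$ we have an exact sequence
\[
0\to\OO\boxtimes\OO(-1)\to E\boxtimes\OO\to V\boxtimes L\to0
\]
for some line bundle $L$. Restricting to a point of $C$ and taking determinants gives $L^k\cong\OO(1)$. Taking the determinant of cohomology along $C$ gives $L^n\cong\OO$. Thus
\begin{equation}\label{eq:torsion}
\OO(n)|_{F_E}\text{ is trivial.}
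\end{equation}
So $X\setminus F_E$ contains a divisor. The general point of any such divisor lies in $X'$, and therefore in $\Delta_E$.

In particular $E$ has a quotient of class $b$, so $\mu(b)\ge\mu(E)$. Equality would give $b=v/d$, which contradicts \eqref{eq:two} because $\chi(b,u)=1$. Therefore
\begin{equation}\label{eq:slopes}
\mu(a)>\mu(b)>\mu(E).
\end{equation}
It follows that $\Delta_E\subset X'$, so $\Delta_E$ is a smooth divisor in $F_E\cup\Delta_E$.

By \eqref{eq:slopes}, the spaces $\PP\Hom(E,W)$, for $W$ stable of class $b$, form a projective bundle over $C$. Over the open set of surjections whose kernel $K$ has $H^1(K)=0$, the spaces $\PP H^0(K)$ form a second projective bundle. By Lemma~\ref{lem:vanish}, $\Delta_E$ is the open subset of this tower where $K/s\OO$ is stable. Hence it is irreducible and birational to $C\times\PP^{n-3}$. Its closure $D$ is the only divisor in $X\setminus F_E$, so $H^1(F_E)=0$.
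\end{proof}

\subsection{The double locus}

The divisor $D$ usually has two branches along a locus of codimension two in $X$. If the branches could be told apart globally, they would produce additional classes in $H^2(F_E)$. The next lemma rules this out.

\begin{lemma}\label{lem:branch}
Suppose that $E$ is general. Then exactly one prime divisor of the normalization of $D$ lies over each prime divisor $\Gamma\subset D$.
\end{lemma}

\begin{proof}
Let $s$ be a general point of $\Gamma$. If $s\in\Delta_E$, then $D$ is smooth at $s$ and we are done. Otherwise we claim that
\[
V_s=W\oplus W'\oplus G
\]
has type (I) or (II), where $W\not\cong W'$ are stable of class $a$ or $b$ respectively, and $G$ is stable. If $s\in X'$, this follows from Lemma~\ref{lem:versal}. If not, then $n/d=2$ and $\Gamma=\PP H^0(E')$, where $E=E'\oplus S$ with $S$ stable. Lemma~\ref{lem:versal} for $E'$ shows that $E'/s\OO$ is a general semistable sheaf. Then $V_s$ has type $(u-v/d,\,v/d)$, which has codimension two by \eqref{eq:two}. It is type (I) because $v/d$ is primitive, and the claim holds with $G=S$.

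Let $\cQ$ be the projective scheme of pairs $(t,K)$, where $K\subset E$ has quotient of class $b$ and $t\in\PP H^0(K)$. It maps to $X\setminus F_E$, bijectively over $\Delta_E$. At a point where
\begin{equation}\label{eq:smooth}
\Hom(E/K,K)=0\qquad\text{and}\qquad H^1(K)=0,
\end{equation}
it is locally a projective bundle over a smooth Quot scheme, so it is smooth of dimension $\chi(v,b)+\deg K-1=n-2$.

There are exactly two points of $\cQ$ over $s$. In type (I) they are given by $K/s\OO=W$ or $W'$, and in type (II) by $E/K=W$ or $W'$. Both satisfy \eqref{eq:smooth}. Indeed, $H^1(K)=0$ by Lemma~\ref{lem:vanish} and \eqref{eq:slopes}. A stable summand of $E/K$ can map nontrivially to $E$ only if it has slope $\mu(E)$. This happens only for $G=S$ as above, and then $K\subset E'$ and $\Hom(S,E')=0$. Consequently $\cQ$ is the normalization of $D$ over a neighbourhood of $s$. It remains to see that monodromy along $\Gamma$ exchanges the two points. Note that the locus of type (I) or (II) has codimension at least two in $X$, so $\Gamma$ is a component of its closure.

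In type (II), consider the ordered pairs $W\not\cong W'$ of class $b$, together with a surjection $E\to W\oplus W'$ up to scaling each factor, and a point $t\in\PP H^0(K')$ such that $K'/t\OO$ is stable, where $K'$ is the kernel. By \eqref{eq:slopes} and Lemma~\ref{lem:vanish}, these data form an open subset of a tower of projective bundles over $C\times C$. This irreducible variety maps onto the part of $\cQ$ lying over the type (II) points with $W\not\cong W'$. So that part is irreducible, as required.

In type (I), let $K'$ be the kernel of $E\to G$. All points of $\PP H^0(K')$ near $s$ have type (I), so this linear space lies in $\Gamma$. By Lemmas~\ref{lem:vanish} and~\ref{lem:versal}, the unordered pair $\{W,W'\}$ varies as $s$ moves in it. If the two points were not exchanged, then $\det W$ would define a nonconstant rational map from a projective space to an elliptic curve, which is impossible.
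\end{proof}

\begin{proof}[Proof of part 3 of Proposition~\ref{prop:top}]
The complement of $F_E\cup\Delta_E$ in $X$ has codimension at least two, so $H^2(F_E\cup\Delta_E)$ is spanned by the hyperplane class. This class vanishes on $F_E$ by \eqref{eq:torsion}, and hence the residue is injective.

Put $m=\dim D$. The residue factors as
\[
H^2(F_E)=H^2(X\setminus D)\to H_{2m-1}(D)\to H^{BM}_{2m-1}(\Delta_E)=H^1(\Delta_E),
\]
and the first arrow is onto because $H^3(X)=0$. Let $\tilde D\to D$ be a projective resolution that is an isomorphism outside the singular locus $\Sigma$. By part 2, $H_{2m-1}(\tilde D)=H^1(\tilde D)=\ell^*H^1(C)$. So it suffices to show that $H_{2m-1}(\tilde D)\to H_{2m-1}(D)$ is onto. By the Mayer--Vietoris sequence, this amounts to the injectivity of
\[
H_{2m-2}(\tilde\Sigma)\to H_{2m-2}(\Sigma)\oplus H_{2m-2}(\tilde D),
\]
where $\tilde\Sigma$ is the preimage of $\Sigma$. A rational element of the kernel is a homologically trivial divisor on $\tilde D$ whose direct image in $D$ is the zero cycle. By Lemma~\ref{lem:branch}, it is exceptional over the normalization of $D$. It therefore vanishes, by the negativity lemma~\cite[Lemma 3.39]{KM}.
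\end{proof}

\begin{example}
For $(n,k)=(4,1)$, a general $E$ is a sum $S_1\oplus S_2$ of line bundles of degree two. The divisor $D\subset\PP^3$ consists of the sections that vanish somewhere. It is an elliptic quartic scroll, with double lines $\PP H^0(S_1)$ and $\PP H^0(S_2)$. Over each line, the normalization restricts to a connected double cover $C\to\PP^1$.\qed
\end{example}

\section{Deformations}\label{sec:def}

\subsection{The symplectic foliation}

Let $\cB$ be the stack of vector bundles $E$ of rank $k+1$ with $H^1(E)=0$ and determinant $[\det V]\in\mathrm{Pic}(C)$, with the scalar automorphisms divided out. The map
\[
f:P\to\cB,\qquad\phi\mapsto E_\phi
\]
is smooth, since its base change along a family of bundles is the family of open sets $F_E\subset\PP H^0(E)$. By Proposition~\ref{prop:compare}, the symplectic leaves of $\sigma$ are the images of the $F_E$.

We recall the structure of the semistable locus $\cB^{ss}$; see~\cite{Tu}. It is the quotient stack of a smooth variety by a reductive group. The good quotient is the linear system $\Lambda\cong\PP^{d-1}$ that records the Jordan--H\"older factors. In particular,
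\begin{equation}\label{eq:acyclic}
H^0(\cB^{ss},\OO)=\CC,\qquad H^i(\cB^{ss},\OO)=0\quad(i>0).
\end{equation}
Each point of $\Lambda$ comes from a unique regular bundle, and the regular locus is smooth over $\Lambda$. Bundles with $m$ distinct factors and given Jordan types form a locus of codimension $\dim\End E-m$. Hence the non-regular locus has codimension at least three, and its points of codimension three are subregular.

Let $P^{ss}=f^{-1}(\cB^{ss})$, with its induced map $c:P^{ss}\to\Lambda$. On the open set $P^{reg}$ where $E_\phi$ is regular, $c$ is smooth and its fibres are leaves. It is also surjective there, by Proposition~\ref{prop:top}. A type of class $v$ with two factors has codimension divisible by $d$. So if $d\ge2$, the complement of $P^{reg}$ has codimension at least two.

\begin{lemma}\label{lem:casimir}
If $d\ge2$, then $c$ is given by $d$ algebraically independent forms $c_1,\dots,c_d$ of degree $n/d$, with no common factor. Every prime divisor that is a union of leaves is cut out by a polynomial in these forms.
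\end{lemma}

\begin{proof}
Everything except the degree $m$ of the forms follows from the properties of $P^{reg}$ just listed. In particular the span of the $c_i$ is determined by $\sigma$, so it is a representation of $\Heis$. The commutator of the two generators acts on it by $e(\pm m/n)$ and has determinant one. Hence $n$ divides $md$.

On the other hand, fix a stable bundle $S$ of class $v/d$. The condition $\Hom(S,E)\ne0$ defines a hyperplane in $\Lambda$. Its preimage is the zero set of the determinant of $\phi:\Hom(S,V)\to\Ext^1(S,\OO)$, a map between spaces of dimension $n/d$. Hence $m\le n/d$.
\end{proof}

Let $\cA$ be the Lie algebroid of the groupoid $P\times_\cB P\rightrightarrows P$. Its de Rham complex is $\Omega^\bullet_{P/\cB}$. The next lemma is the infinitesimal form of the symplectic groupoid considered by Safronov~\cite{Sa}; we give a direct proof.

\begin{lemma}\label{lem:algebroid}
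The isomorphism \eqref{eq:tangent} identifies $\cA$ with the cotangent Lie algebroid of $\sigma$. Consequently $H^\bullet_\sigma(P)=\mathbb H^\bullet(P,\Omega^\bullet_{P/\cB})$.
\end{lemma}

\begin{proof}
The anchors agree by Proposition~\ref{prop:compare}. So the two brackets differ by a tensor $\beta\in H^0(\Lambda^2T_P\otimes\Omega^1_P)$ that takes values in the kernel of the anchor. If $d=1$, this kernel is generically zero.

If $d\ge2$, the kernel over $P^{reg}$ is $c^*\Omega^1_\Lambda=\ker(\OO(-n/d)^d\to\OO)$. Thus $\beta$ is given by sections $\beta_i\in H^0(P,\Lambda^2T_P(-n/d))$ with $\sum c_i\beta_i=0$. By Bott's formula they vanish unless $n/d=2$, in which case they are constant bivectors on $\CC^n$. The relation then says that
\[
\textstyle\sum c_i(x)\beta_i=x\wedge Yx
\]
for some linear map $Y$. If $x\wedge Yx\ne0$ at some point, then the derivative of the right-hand side there has rank at least $n-1$. But the left-hand side takes values in a space of dimension at most $d=n/2<n-1$. So both sides vanish, and the $\beta_i$ are zero.
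\end{proof}

\subsection{The unstable locus}

The following lemma adapts the weight argument of Teleman~\cite{Te}.

\begin{lemma}\label{lem:unstable}
Restriction gives an isomorphism $H^\bullet_\sigma(P)\cong\mathbb H^\bullet(P^{ss},\Omega^\bullet_{P/\cB})$.
\end{lemma}

\begin{proof}
We remove the finitely many unstable Harder--Narasimhan strata $Z\subset P$ one at a time. Each is smooth and $\cA$-invariant; let $N$ be its normal bundle. The local cohomology of $\OO$ along $Z$ has an exhaustive filtration by $\cA$-modules, with quotients $N_m=\mathrm{Sym}^mN\otimes\det N$ for $m\ge0$. So it suffices to show that each complex $\Lambda^\bullet\cA^*|_Z\otimes N_m$ is locally acyclic.

Locally on $Z$, split the Harder--Narasimhan filtration as $E_1\oplus\dots\oplus E_r$. The isotropy algebra of $\cA$ at $\phi$ is $\End(E_\phi)/\CC$. The endomorphism acting by $-i$ on $E_i$ therefore gives a section $\xi$ of $\cA|_Z$ that is killed by the anchor. The Lie derivative along $\xi$ is then $\OO_Z$-linear, and it is null-homotopic by Cartan's formula.

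We claim that it is invertible. The operator $[\xi,-]$ maps $\cA_\phi$ into the isotropy algebra, where its eigenvalues are nonnegative because $\Hom(E_i,E_j)=0$ for $i<j$. So the eigenvalues on $\Lambda^\bullet\cA_\phi^*$ are nonpositive. The eigenvalues on $N_\phi=\bigoplus_{i<j}\Ext^1(E_i,E_j)$ are the negative integers $i-j$. Thus all eigenvalues on the complex are negative.
\end{proof}

\subsection{The semistable locus}

\begin{proposition}\label{prop:bound}
We have $H^1_\sigma(P)=0$ and $\dim H^2_\sigma(P)\le2$.
\end{proposition}

\begin{proof}
Let $\cH^j$ be the relative de Rham cohomology sheaves of $f$ over $\cB^{ss}$. We will show that
\[
\cH^0=\OO,\qquad\cH^1=0,\qquad\cH^2\subset H^1(C)\otimes\OO.
\]
The proposition then follows from Lemma~\ref{lem:unstable}, the Leray spectral sequence and \eqref{eq:acyclic}.

Take a smooth chart $\operatorname{Spec}R\to\cB^{ss}$ carrying a family of bundles, with $R$ a domain. Let $F\to\operatorname{Spec}R$ be the pullback of $f$, and let $M$ be the cone of $R\to R\Gamma(F,\Omega^\bullet_{F/R})$. The latter is computed by a bounded \v Cech complex of flat modules. So the derived fibre of $M$ at a prime $\mathfrak p$ is the reduced de Rham cohomology $\tilde H^\bullet(F_{\mathfrak p})$, which lies in degree $-1$ if the fibre is empty. If $\mathfrak p$ has height $h$, the Koszul resolution of the residue field gives
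\[
\Ext^j_{R_{\mathfrak p}}(k(\mathfrak p),M_{\mathfrak p})\cong\tilde H^{j-h}(F_{\mathfrak p}).
\]
Proposition~\ref{prop:top} applies to the geometric fibres by the Lefschetz principle. The bundle at $\mathfrak p$ is regular if $h\le2$, and regular or subregular if $h=3$. Hence these groups vanish for $j\le1$, and also for $j=2$ unless $h=0$. But if $H^j(M)$ is the lowest nonzero cohomology module and $\mathfrak p$ is an associated prime of it, then this $\Ext^j$ is nonzero. We conclude that $\cH^0=\OO$, that $\cH^1=0$, and that $\cH^2$ is torsion-free.

The divisors $\Delta_E$ form a smooth family $\Delta\to\operatorname{Spec}R$, and there is a residue map
\[
\mathrm{Res}:H^2_{dR}(F/R)\to H^1_{dR}(\Delta/R).
\]
Part 3 of Proposition~\ref{prop:top}, applied at the generic point, gives a unique injection $\rho:H^2_{dR}(F/R)\to H^1(C)\otimes\operatorname{Frac}R$ such that $\mathrm{Res}=\ell^*\rho$ generically. It remains to show that $\rho$ has no poles.

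Localize at a prime of height one, with uniformizer $t$. The closed fibre of $\Delta$ is geometrically connected, so $H^1_{dR}(\Delta/R)$ has no $t$-torsion. Suppose that $y=t^m\rho(x)$ is regular and nonzero modulo $t$, with $m>0$. Then $\ell^*y=t^m\mathrm{Res}(x)$ vanishes on the closed fibre. This contradicts the injectivity of $\ell^*$ in part 2 of Proposition~\ref{prop:top}.
\end{proof}

\subsection{The elliptic components}

\subsubsection*{Poisson structure}

We first check that the point $[\hs_\tau]\in\PP\Hom(\Lambda^2,S^2)$ is not constant in $\tau$. A general leaf $L$ is the quotient of $F_E$ by a free action of the torus $(\CC^\times)^{d-1}$, and $H^1(F_E)=0$. The Gysin sequences show that $H^2(L)$ and $H^2(F_E)$ differ only in weight two. By Proposition~\ref{prop:top}, the weight-three part of $H^2(L,\mathbb Q)$ is therefore $H^1(C,\mathbb Q)(-1)$. So the foliation determines $C$ up to isogeny. It follows that the map
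\begin{equation}\label{eq:family}
(\tau,\lambda)\mapsto\lambda\hs_\tau\in\PB_n^\Heis,\qquad\lambda\in\CC^\times,
\end{equation}
has discrete fibres.

\begin{proof}[Proof of Theorem~\ref{thm:poisson}]
Let $Z$ be the tangent space of $\PB_n$ at $\hs_\tau$, and let $\Eu$ be the Euler vector field. Projection to $P$ sends $Z$ to Poisson cocycles. An element of the kernel has the form $\Eu\wedge Y$, where $Y$ is linear and induces a Poisson vector field on $P$. Since $H^1_\sigma(P)=0$, the kernel is zero.

The bundles $\Lambda^jT_P$ have no higher cohomology, so Poisson cohomology is computed by global polyvectors. The coboundaries form a copy of $\mathfrak{pgl}_n$, and Proposition~\ref{prop:bound} gives
\[
\dim Z\le(n^2-1)+\dim H^2_\sigma(P)\le n^2+1.
\]
The tangent space $\mathfrak{pgl}_n\subset Z$ to the orbit has no $\Heis$-invariants, by Schur's lemma. Hence $Z\supset\mathfrak{pgl}_n\oplus Z^\Heis$. By \eqref{eq:family}, the scheme $\PB_n^\Heis$ has dimension at least two at $\hs_\tau$. So equality holds throughout, $\PB_n^\Heis$ is a smooth surface there, and
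\begin{equation}\label{eq:split}
Z=\mathfrak{pgl}_n\oplus Z^\Heis.
\end{equation}
The action map $\mathrm{PGL}_n\times\PB_n^\Heis\to\PB_n$ has smooth source and is bijective on tangent spaces, so it is a local isomorphism. Finally, \eqref{eq:family} is a map of smooth surfaces with discrete fibres, and is therefore open.
\end{proof}

\subsubsection*{Quantization}

\begin{proof}[Proof of Theorem~\ref{thm:quantum}]
Let $\cX$ be the schematic closure of
\[
\{(p,\eta):\eta\ne0,\ -2\pi in\eta\,p\in\QA_n\}\subset\Hom(\Lambda^2,S^2)\times\CC.
\]
This is the deformation to the tangent cone. It is flat over $\CC$, its nonzero fibres are open subsets of $\QA_n$, and its central fibre is $\PB_n$ by Theorem~\ref{thm:kont}. By Theorem~\ref{thm:poisson}, the map $\cX\to\CC$ is smooth of relative dimension $n^2+1$ near $(\hs_\tau,0)$. By \eqref{eq:split}, the fixed locus $\cX^\Heis$ is a smooth threefold there, and the action map $\mathrm{GL}_n\times\cX^\Heis\to\cX$ is a submersion.

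According to \eqref{eq:p}, the map
\[
(\tau',\lambda,\eta)\mapsto\Big(\frac{p(\tau',\lambda\eta)}{-2\pi in\eta},\ \eta\Big)\in\cX^\Heis
\]
is holomorphic near $(\tau,1,0)$, and it restricts to \eqref{eq:family} at $\eta=0$. So $(\tau,1,0)$ is isolated in its fibre, and the map is open in a neighbourhood of this point. Compose with the action map and restrict to a small $\eta\ne0$. We find that $\QA_n$ is smooth of dimension $n^2+1$ at $Q_{n,k}(\tau,\eta)$, and that the orbits of the algebras $Q_{n,k}(\tau',\eta')$ cover a neighbourhood of this point.

The family depends meromorphically on $(\tau,\eta)$ in a connected manifold, so the Zariski closure of the union of its orbits is irreducible. It contains an open subset of $\QA_n$, and is therefore a component.
\end{proof}

\section{Quantization of the Casimirs}\label{sec:centre}

Theorem~\ref{thm:poisson} allows us to quantize central elements without computing Kontsevich's star product. We begin with the classical statement.

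\begin{lemma}\label{lem:centre}
For every $\tau$, the Casimirs of $\hs_\tau$ form a polynomial ring on $d$ generators of degree $n/d$.
\end{lemma}

\begin{proof}
The divergence of $\hs_\tau$ is a traceless linear vector field that commutes with $\Heis$, so it is zero. Thus every Hamiltonian vector field $X_g$ preserves the volume form. The irreducible factors of a homogeneous Casimir cut out divisors in $P$ that are unions of leaves. So we must find these divisors and show that their equations are Casimirs.

Suppose that $d\ge2$. By Lemma~\ref{lem:casimir}, it is enough to show that each $c_i$ is a Casimir. The vector field $X_{c_i/c_j}$ kills all rational functions of degree zero, so it equals $h\Eu$ with $h$ of degree zero. Its divergence is $nh$, so $h=0$. Since the $c_i$ have no common factor, it follows that $X_{c_i}=c_iY$ for a single linear Poisson vector field $Y$. By Theorem~\ref{thm:poisson}, $Y$ is a multiple of $\Eu$. As $Y(c_i)=0$, it vanishes.

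Suppose that $d=1$. Then $n$ is odd, and the coefficient $g$ of $\Eu\wedge\hs_\tau^{(n-1)/2}$ is a form of degree $n$ cutting out the complement of the open leaf $F_E$. It is a Casimir, because $[X_h,\Eu]$ is a multiple of $X_h$ for homogeneous $h$, and $X_h\wedge\hs_\tau^{(n-1)/2}=0$. Since $H^1(F_E)=0$, it is a power of an irreducible form. That form is semi-invariant under $\Heis$, so its degree is divisible by $n$. Hence $g$ is irreducible and generates the Casimirs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:centre}]
Let $A$ be the flat graded $\CC[[\hbar]]$-algebra $Q_{n,k}(\tau,\hbar)$. By Theorem~\ref{thm:kont}, it is the quantization of $\hbar\gamma$ for some formal arc $\gamma$ in $\PB_n$ that starts at a nonzero multiple of $\hs_\tau$.

By Theorem~\ref{thm:poisson} and Lemma~\ref{lem:centre}, the scheme $\PB_n$ is smooth near $\gamma(0)$, and the space of Casimirs of any given degree has constant dimension there. These spaces therefore form a vector bundle, so every homogeneous Casimir of $\hs_\tau$ extends along $\gamma$. By Theorem~\ref{thm:kont}, it lifts to a central element of $A$. Conversely, the centre of $A$ is a saturated submodule whose reduction modulo $\hbar$ consists of Casimirs. By Nakayama's lemma in each degree, the centre is a polynomial ring over $\CC[[\hbar]]$ on $d$ generators of degree $n/d$.

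In each degree, this description is a statement about the ranks of matrices that depend meromorphically on $\eta$. We have verified it over $\CC((\eta))$, so it holds outside a discrete set. Taking all degrees together excludes only countably many values of $\eta$.
\end{proof}

\end{document}
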